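\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{assumption}{Assumption}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbb P}
\newcommand{\HH}{\mathfrak H}
\newcommand{\vt}{\vartheta}
\newcommand{\ve}{\varepsilon}
\newcommand{\bX}{\mathbf X}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}

\title{Multiplicative fractional noise: local asymptotic mixed normality and efficient estimation via Malliavin calculus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a multidimensional elliptic differential equation with multiplicative fractional noise, observed at high frequency on a fixed interval. The Hurst index, the noise level and a parameter of the diffusion coefficient are unknown. We prove local asymptotic mixed normality for every $H\in(1/4,1)$, which is the whole range where such equations have a canonical meaning. The vector fields need not commute and the Fisher information is explicit. We then construct a computable estimator that attains the resulting lower bound and does not use the drift. Finally, for a growing number of particles with mean-field drift and multiplicative fractional noise, we prove joint local asymptotic normality in the drift, diffusion and Hurst parameters. The main tool is an integration by parts performed on all the observations at once.
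\end{abstract}

\tableofcontents

\section{Introduction}

Differential equations driven by a fractional Brownian motion (fBm) describe systems whose random input has memory. For prices, populations or interacting agents, the intensity of that input usually depends on the state. This leads to the model
\begin{equation}\label{eq:model}
dX_t=b(\beta,X_t)\,dt+e^{\tau}\sigma(\beta,X_t)\,dB^H_t,\qquad t\in[0,1],
\end{equation}
where $X$ takes values in $\R^d$ and $B^H$ is an $m$-dimensional fBm. The equation is driven by the canonical geometric rough path over $B^H$, which for $m\ge2$ exists exactly when $H>1/4$ \cite{CQ,FV}. We observe
\[
\bX=(X_{k/n})_{0\le k\le n},\qquad n\to\infty,
\]
and ask how accurately $\vt=(\tau,\beta,H)$ can be estimated.

For Brownian noise the answer is given by the local asymptotic mixed normality (LAMN) property. It was obtained under structural restrictions by Dohnal \cite{Doh} and by Genon-Catalot and Jacod \cite{GJ}, and for general elliptic diffusions by Gobet \cite{Gob}. Degenerate diffusions are treated in \cite{FO}. These works write the likelihood as a product of transition densities.

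With fractional noise there is no such product, and efficiency results concern models whose likelihood is explicit for another reason. One class consists of Gaussian observations. Brouste and Fukasawa \cite{BF} proved local asymptotic normality (LAN) for a scaled fBm and found that the rate matrix cannot be diagonal. Efficient estimators are given in \cite{FT}, and further Gaussian models in \cite{ST,CSZ}. Another class consists of continuously observed equations with an unknown drift, where Girsanov's theorem applies \cite{LNT,Chi}. For nonconstant $\sigma$ there are estimators based on quadratic variations, see \cite{BL,KS} and, in the rough case, \cite{LN}. To our knowledge, neither the LAMN property nor an efficient estimator is known for \eqref{eq:model}, even when $H>1/2$. The recent survey \cite{ABP} describes inference under multiplicative noise as ``still in its infancy''.

The same questions arise for particle systems. Amorino, Nourdin and Shevchenko \cite{ANS} estimate a linear drift parameter from continuously observed particles with additive fractional noise and $H\ge1/2$. They leave discrete observations, efficiency and multiplicative noise open. Contrast estimators from discrete data are studied in \cite{APS}, still for additive noise, and \cite{ACM} estimates the drift from independent copies with multiplicative noise. In the Brownian case, LAN for the drift is due to Della Maestra and Hoffmann \cite{DH}.

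We prove three results, each for every $H\in(1/4,1)$. Theorem \ref{th:lamn} is the LAMN property of \eqref{eq:model}, jointly in $(\tau,\beta,H)$. Theorem \ref{th:est} gives an efficient estimator. Theorem \ref{th:ips} is the joint LAN property for $N\to\infty$ discretely observed particles with multiplicative noise, where $N$ may grow like any power of $n$.

We take from \cite{Gob} the idea that the score is the conditional expectation of a Skorohod integral $\delta(u)$. Here $u$ is a shift of the noise that moves the observations as a change of parameter would. In our setting a single $u$ must match $nd$ observations, and its defining equation involves unobserved L\'evy areas. We solve this equation in the basis dual to the increments of the fBm. That basis is badly conditioned, but its restrictions to the sampling intervals satisfy a bound free of $n$ (Lemma \ref{l:noise}, Point 2). As a result the nonlinear terms have relative size $n^{1/2-2H}$ for $H\le1/2$, and $n^{H-1}$ for $H\ge1/2$. A differential identity in the parameter then turns the approximation of the score into one of the likelihood ratio. No density estimate is needed.

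Section \ref{s:ass} defines the estimators and Section \ref{s:main} states the results. Their limits are discussed in Section \ref{s:concl}. Section \ref{s:prelim} collects the tools. The main proofs are in Section \ref{s:proofs} and the auxiliary ones in Section \ref{s:aux}.

\subsection*{Notation}
The letters $c$ and $\eta$ denote a generic constant and an arbitrarily small positive number. We write $\|\cdot\|_p$ for the norm of $L^p(\Omega)$, $F:Q=\tr(FQ^T)$ for matrices, and $\la F\ra=\frac1{2\pi}\int_{-\pi}^\pi F(\lambda)d\lambda$. We abbreviate $X_{k/n}$ to $X_k$ and set $\Delta X_k=X_{k+1}-X_k$. The law of $\bX$ is $P^n_\vt$. A likelihood ratio means the density of the absolutely continuous part.

\section{Estimators and assumptions}\label{s:ass}

The parameter set is $\R\times\Theta\times(1/4,1)$, with $\Theta\subset\R^q$ compact and convex. The true value $\vt_0=(\tau_0,\beta_0,H_0)$ is an interior point. Put
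\[
a=\sigma\sigma^T,\qquad \ve=e^\tau n^{-H}.
\]

\begin{assumption}[Regularity]\label{as:reg}
For an open set $O\subset\R^d$, the functions $b,\sigma$ are smooth near $\Theta\times O$ and $a$ is positive definite there. The variable $X_0$ is independent of $B^H$ and its law does not depend on $\vt$. Under $\vt_0$, the solution almost surely stays in $O$ on $[0,1]$.
\end{assumption}

For other parameter values, a path that leaves $O$ or explodes is sent to a cemetery state. No growth condition is imposed.

Following \cite{BF}, for $h=(h_\tau,h_\beta,h_H)$ we use the rate matrix
\[
r_nh=n^{-1/2}(h_\tau+h_H\log n,\ h_\beta,\ h_H).
\]
Adding $r_nh$ to $\vt$ adds $n^{-1/2}h$ to $(\log\ve,\beta,H)$. The spectral density of fractional Gaussian noise is
\[
f_H(\lambda)=4c_H^2\sin^2(\lambda/2)\sum_{j\in\mathbb Z}|\lambda+2\pi j|^{-1-2H},
\]
where $c_H>0$ is fixed by $\la f_H\ra=1$. We set $\ell_H=\frac12\partial_H\log f_H$ and often omit the index $H$. With $\dot a=h_\beta\cdot\partial_\beta a$, let
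\[
C_0^h=h_\tau a^{-1}+\tfrac12a^{-1}\dot aa^{-1},\qquad C_1^h=h_Ha^{-1}.
\]
The Fisher information is the symmetric random matrix $\Gamma$ given, at $\vt_0$, by
\begin{equation}\label{eq:Gamma}
h^T\Gamma h=2\int_0^1\Big\la\tr\Big[\big((h_\tau+h_H\ell)I_d+\tfrac12a^{-1}\dot a(\beta_0,X_t)\big)^2\Big]\Big\ra dt.
\end{equation}
The matrix being squared is $(C_0^h+\ell C_1^h)a$. We denote by $\Gamma_n(\vt)$ the Riemann sum of \eqref{eq:Gamma} on the observation grid, computed at $\vt$.

\paragraph{An observable score.}
A \emph{filter} is a polynomial $g(\lambda)=\sum_{j\ge0}g^{(j)}e^{ij\lambda}$ with real coefficients and $g(0)=0$. It may depend on $n$, provided its degree and coefficients are bounded by a power of $\log n$. Write $(g*\Delta X)_k=\sum_jg^{(j)}\Delta X_{k+j}$. For two filters and a symmetric matrix function $C$, define
\begin{equation}\label{eq:T}
T_n(\vt;C,g,g')=\frac1{\sqrt n}\sum_k\Big[\ve^{-2}(g*\Delta X)_k^TC(X_k)(g'*\Delta X)_k-\tr\big(C(X_k)a(\beta,X_k)\big)\la g\bar g'f_H\ra\Big].
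\end{equation}
Such sums run over the $k\ge0$ for which all terms are observed.

We use two filters that approximately whiten the noise. Fix a smooth even $\varsigma:\R\to[0,1]$ equal to $0$ on $[-1,1]$ and to $1$ outside $[-2,2]$. Let $L=\lceil\log n\rceil$. For $j=0,1$, let $\mathcal P_j$ be the Fourier partial sum of order $L^2$ of $\varsigma(L\lambda)\ell_H^jf_H^{-1/2}/(1-\cos\lambda)$ on $[-\pi,\pi]$, and set
\[
g_j(\lambda)=e^{i(L^2+1)\lambda}(1-\cos\lambda)\mathcal P_j(\lambda).
\]
The vector $S_n(\vt)\in\R^{q+2}$ is defined by
\begin{equation}\label{eq:S}
h\cdot S_n(\vt)=T_n(\vt;C_0^h,g_0,g_0)+T_n(\vt;C_1^h,g_0,g_1).
\end{equation}

\paragraph{The estimator.}
Let $U_k=X_{k+2}-2X_{k+1}+X_k$, $U_k'=X_{k+4}-2X_{k+2}+X_k$ and $v_n(\beta)=n^{-1}\sum_kU_k^Ta(\beta,X_k)^{-1}U_k$. We start from
\begin{gather*}
\tilde H=\frac12\log_2\frac{\sum_k|U_k'|^2}{\sum_k|U_k|^2},\qquad
\tilde\beta\in\arg\min_{\beta\in\Theta}\Big\{d\log v_n(\beta)+\frac1n\sum_k\log\det a(\beta,X_k)\Big\},\\
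\tilde\tau=\tilde H\log n+\frac12\log\frac{v_n(\tilde\beta)}{d(4-4^{\tilde H})}.
\end{gather*}
Round $(\tilde\tau,\tilde\beta,\tilde H)$ to a point $\tilde\vt_n$ of $r_n\mathbb Z^{q+2}$, by taking integer parts after applying $r_n^{-1}$. Le Cam's one-step correction gives
\begin{equation}\label{eq:est}
\hat\vt_n=(\hat\tau_n,\hat\beta_n,\hat H_n)=\tilde\vt_n+r_n\Gamma_n(\tilde\vt_n)^{-1}S_n(\tilde\vt_n).
\end{equation}
It takes an arbitrary value if some step is undefined. It involves neither the drift nor any iterated integral. The next condition is needed only for estimation.

\begin{assumption}[Identifiability]\label{as:id}
Almost surely under $\vt_0$, the matrix $\Gamma$ is invertible, and there are no $\beta\ne\beta_0$ and $c>0$ such that $a(\beta,X_t)=c\,a(\beta_0,X_t)$ for all $t\in[0,1]$.
\end{assumption}

\section{Main results}\label{s:main}

\subsection{Local asymptotic mixed normality}

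Let $Z$ be a standard Gaussian vector independent of $X$.

\begin{theorem}[LAMN]\label{th:lamn}
Let $H_0\in(1/4,1)$ and let Assumption \ref{as:reg} hold. For every bounded sequence $(h_n)$, under $\vt_0$,
\[
\log\frac{dP^n_{\vt_0+r_nh_n}}{dP^n_{\vt_0}}=h_n\cdot S_n(\vt_0)-\frac12h_n^T\Gamma_n(\vt_0)h_n+o_\P(1).
\]
Moreover $\Gamma_n(\vt_0)\to\Gamma$ almost surely, and $S_n(\vt_0)\to\Gamma^{1/2}Z$ stably in law.
\end{theorem}

For known $H=1/2$ and smooth coefficients, this recovers the theorem of \cite{Gob}. For $d=1$, constant $\sigma$ and $b=0$, it recovers the LAN property of \cite{BF}. If $\tau$ is known, the choice $h_n=(-u,h_\beta,u/\log n)$ gives LAMN with rate $\sqrt n\log n$ for $H$. The theorem also covers any fixed number of particles whose drift and diffusion coefficient depend smoothly on the empirical measure.

\subsection{Efficient estimation}

When $\Gamma$ is almost surely invertible, Theorem \ref{th:lamn} and the local asymptotic minimax theorem \cite{Jeg,LY} give the following bound. For all estimators $\vt_n^*$ and every bounded, continuous, symmetric loss $\mathsf w$ with convex sublevel sets,
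\begin{equation}\label{eq:minimax}
\lim_{R\to\infty}\liminf_n\sup_{|h|\le R}\E_{\vt_0+r_nh}\,\mathsf w\big(r_n^{-1}(\vt^*_n-\vt_0)-h\big)\ge\E\,\mathsf w(\Gamma^{-1/2}Z).
\end{equation}

\begin{theorem}[Efficiency]\label{th:est}
Let $H_0\in(1/4,1)$ and let Assumptions \ref{as:reg} and \ref{as:id} hold. Then
\[
r_n^{-1}(\hat\vt_n-\vt_0)=\Gamma^{-1}S_n(\vt_0)+o_\P(1)\longrightarrow\Gamma^{-1/2}Z
\]
stably in law, and $\hat\vt_n$ attains \eqref{eq:minimax}. In particular,
\[
\sqrt n(\hat H_n-H_0)\xrightarrow{\mathcal L}\mathcal N\Big(0,\frac1{2d\,(\la\ell_{H_0}^2\ra-\la\ell_{H_0}\ra^2)}\Big).
\]
\end{theorem}

The last variance does not depend on $b$, $\sigma$ or $m$. The Hurst index is therefore exactly as hard to estimate from \eqref{eq:model} as from $d$ independent fBms with a common unknown scale.

\subsection{Interacting particle systems}

Let $m=d$ and $\mu_t^N=\frac1N\sum_i\delta_{X^i_t}$. Consider
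\begin{equation}\label{eq:ips}
dX^i_t=\sum_{l=1}^{q'}\alpha_lb_l(X^i_t,\mu^N_t)\,dt+e^\tau\sigma(\beta,X_t^i)\,dB^{i,H}_t,\qquad i=1,\dots,N,
\end{equation}
with independent fBms and $b_l(x,\mu)=\int b_l(x,y)\mu(dy)$. Let $P^{n,N}_{\alpha,\vt}$ be the law of $(X^i_{k/n})_{i,k}$.

\begin{assumption}\label{as:ips}
The functions $b_l(x,y)$, $\sigma$ and $\sigma^{-1}$ are bounded together with all their derivatives. The initial values are i.i.d.\ and independent of the noise, with a fixed law having all moments.
\end{assumption}

Let $\bar X$ solve the McKean--Vlasov equation at $(\alpha_0,\vt_0)$, in which $\mu^N_t$ is replaced by the law $\mu_t$ of $\bar X_t$. It is well posed by \cite{CL}. Let $\mathcal K_H$ be the operator of the fractional Girsanov theorem, recalled in \eqref{eq:K}. Define
\begin{equation}\label{eq:Psi}
A_l=\mathcal K_{H_0}\big[e^{-\tau_0}\sigma(\beta_0,\bar X_\cdot)^{-1}b_l(\bar X_\cdot,\mu_\cdot)\big],\qquad\Psi_{ll'}=\E\int_0^1A_l(t)\cdot A_{l'}(t)\,dt,
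\end{equation}
and compute $\Gamma$ along $\bar X$.

\begin{theorem}[Joint LAN]\label{th:ips}
Let $H_0\in(1/4,1)$ and let Assumption \ref{as:ips} hold. Let $N\to\infty$ with $N\le n^c$ for some $c>0$. There are statistics $S_n',\bar S_n$ such that, for all $(h',h)$ and under $(\alpha_0,\vt_0)$,
\[
\log\frac{dP^{n,N}_{\alpha_0+N^{-1/2}h',\ \vt_0+N^{-1/2}r_nh}}{dP^{n,N}_{\alpha_0,\vt_0}}=h'\cdot S_n'+h\cdot\bar S_n-\frac12h'^T\Psi h'-\frac12h^T\E[\Gamma]h+o_\P(1),
\]
and $(S_n',\bar S_n)$ converges in law to $\mathcal N(0,\operatorname{diag}(\Psi,\E\Gamma))$.

If the particles are observed continuously and $\vt_0$ is known, the log-likelihood is quadratic in $\alpha$. When $\Psi$ is invertible, its maximizer satisfies $\sqrt N(\hat\alpha_N-\alpha_0)\to\mathcal N(0,\Psi^{-1})$ in law.
\end{theorem}

Thus neither discrete sampling nor ignorance of the noise parameters reduces the information on the drift.

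\section{Conclusion and future perspectives}\label{s:concl}

For one elliptic equation, Theorems \ref{th:lamn} and \ref{th:est} give the optimal rate, the optimal limit law and an estimator reaching both. Theorem \ref{th:ips} is less complete. The interaction enters only the drift, and we do not construct an estimator that attains the joint bound from discrete data.

Two further cases are not treated. For $H\le1/4$, commuting vector fields still define a solution, but our error terms no longer vanish. For hypoelliptic equations, the L\'evy areas enter at leading order and cannot be handled as a perturbation.

\section{Preliminaries}\label{s:prelim}

Unless stated otherwise we work in the \emph{bounded case}. This means that $O=\R^d$, that $X_0$ has all moments, and that $b,\sigma,a^{-1}$ are bounded with all their derivatives in $(\beta,x)$. In this case we also allow $b$ to depend on time, in a uniformly $H_0$-H\"older way.

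The process $X$ is the solution at $\vt_n=\vt_0+N^{-1/2}r_nh_n$, where $(h_n)$ is any bounded sequence and $1\le N\le n^c$. The solution at $\vt_0$ is $X^0$. Objects attached to the noise are computed at $H=H_n$. Since $n^{H_n}/n^{H_0}\to1$, powers of $n$ may be evaluated at $H_0$. Put
\[
\omega_n=n^{-\min(H,1-H)}.
\]
The condition $H_0>1/4$ says that
\begin{equation}\label{eq:gain}
n^{(1/2-H)_+}\,\omega_n\quad\text{decays like a negative power of }n.
\end{equation}

\subsection{Malliavin calculus for fractional Brownian motion}

Let $\HH$ be the real Hilbert space of the $g\in L^2(\R,d\lambda/2\pi)$ with $g(-\lambda)=\overline{g(\lambda)}$. Let $W=(W^1,\dots,W^m)$ consist of independent isonormal processes on $\HH$, independent of $X_0$. We define all fBms at once by
\[
B^H_t=W(\kappa^H_t),\qquad\kappa_t^H(\lambda)=c_H\frac{e^{it\lambda}-1}{i\lambda}|\lambda|^{1/2-H}.
\]
We write $D$, $\delta$ and $\|\cdot\|_{j,p}$ for the derivative, the divergence and the Sobolev norms over $\HH^m$ \cite{Nua,NP}. For $g\in\HH$, $D_g$ is the derivative in the direction $g$, placed in any one of the $m$ coordinates. We use the Poincar\'e inequality, the equivalence of Sobolev norms on a finite sum of chaoses, and
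\begin{equation}\label{eq:mall}
\|\delta(u)\|_p\le c\|u\|_{1,p},\qquad\delta(Fu)=F\delta(u)-\la DF,u\ra,\qquad\|F\|_{j,p}\le c\|F\|_p^{1-j/l}\|F\|_{l,p}^{j/l}\quad(j\le l).
\end{equation}

The notation $F\prec c_n$ means that $\|F\|_p\le c_{p,\eta}n^\eta c_n$ for all $p$ and $\eta$, uniformly in all other indices. It is preserved by maxima over polynomially many variables. We write $F=O_\infty(c_n)$ if the same holds for all Sobolev norms and, for a random field $F(x)$, for all derivatives in $x$. By Sobolev embedding with the weight $(1+|x|)^{-1}$, this property survives evaluation at a point which is $O_\infty(1)$.

The dilation $g\mapsto n^{1/2}g(n\,\cdot)$ is unitary, and maps $n^H\kappa^H_{u/n}$ to $\kappa_u^H$ for every $H$. We express the following elements in the dilated variable. The normalized increments are
\[
n^H(B^H_{(k+1)/n}-B^H_{k/n})=W(e_k),\qquad e_k=e^{ik\lambda}\kappa_1^H.
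\]
For a $2\pi$-periodic $F$ one has $\la Fe_k,e_l\ra=\la Ffe^{i(k-l)\lambda}\ra$. Set
\[
w_k=f^{-1/2}e_k,\qquad e_k^\vee=f^{-1}e_k,\qquad\dot e_k=\partial_He_k,\qquad e_k^\perp=\dot e_k-\ell e_k.
\]
The $w_k$ are orthonormal and $\la e_k^\vee,e_l\ra=1_{k=l}$. As $\dot e_k/e_k$ is real, $\la\dot e_k,e_l\ra=\frac12\partial_H\la e_k,e_l\ra$. Hence $\la e_k^\perp,e_l\ra=0$ for all $k,l$. For $y=(y_k)_{0\le k<n}$, scalar or vector valued, let
\[
\mathsf Ey=\sum_ky_ke_k^\vee,\qquad\mathsf Py=\sum_ky_ke_k^\perp.
\]
Let $\HH_k\subset\HH$ be the closed span of the increments of $\kappa^H$ inside $[k/n,(k+1)/n]$, and let $\pi_k$ be the projection onto it. Finally, $|g|_1$ is the total variation of $t\mapsto\E[B_t^{H,1}W^1(g)]$ on $[0,1]$.

\subsection{Rough differential equations}

Consider $dy_t=V_0(t,z,y_t)dt+V(z,y_t)dB^H_t$, with a finite-dimensional parameter $z$. Assume that $V$ and all its derivatives are bounded. Assume that $V_0$ and each of its derivatives in $(z,y)$ is bounded by an integrable function of $t$. The next statement gathers results of \cite{FV,CLL,Ina,BFRS}. The dependence on $z$ and $H$ is explained in Section \ref{s:aux}.

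\begin{proposition}\label{p:rde}
Let $H,H'$ range over a compact subset of $(1/4,1)$, and let $\gamma>1/4$ be smaller than its minimum. The following hold uniformly.
\begin{enumerate}
\item The map $(z,y_0)\mapsto y_t-y_0$ is smooth, and is bounded with all its derivatives, in every norm $\|\cdot\|_{j,p}$.
\end{enumerate}
If the bounds on $V_0$ are uniform in $t$, then in addition:
\begin{enumerate}\setcounter{enumi}{1}
\item The $C^\gamma$ distance between the solutions at $(z,H)$ and $(z',H')$ is $O(|z-z'|+|H-H'|)$ in every $L^p$.
\item The increment $y_t-y_s$ equals $\int_s^tV_0(r,z,y_s)dr$ plus its Taylor expansion of order $l$ in the iterated integrals of $B^H$, up to $O(|t-s|^{(l+1)H-\eta}+|t-s|^{1+H-\eta})$ in every $L^p$.
\item The $\gamma$-H\"older seminorm of $y$ is at most $c(1+\mathcal R)^{1/\gamma}$, where $\mathcal R$ has Gaussian tails. The Wong--Zakai approximations of $y$ converge in probability, uniformly in $(z,H)$.
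\end{enumerate}
\end{proposition}

We record two consequences. First, suppose that $(z,H)$ changes by $O(c_n)$, with $n^{-c}\le c_n\le1$. Then
\begin{equation}\label{eq:lip}
y_t\text{ and all its derivatives in }(z,y_0)\text{ change by }O_\infty(c_n).
\end{equation}
This follows by interpolating between Points 1 and 2, using \eqref{eq:mall} and the Landau--Kolmogorov inequality. Second, shifting $W$ by $z_1g/|g|_1+z_2g'/|g'|_1$ adds an admissible drift whenever the associated paths are absolutely continuous. Point 1 then gives, for $F$ bounded with all derivatives,
\begin{equation}\label{eq:dir}
\|D_gF(X_t)\|_{j,p}\le c|g|_1,\qquad\|D_gD_{g'}F(X_t)\|_{j,p}\le c|g|_1|g'|_1.
\end{equation}

\subsection{Technical results}

\begin{lemma}\label{l:noise}
Uniformly for $H$ near $H_0$:
\begin{enumerate}
\item $|\la e_0,e_k\ra|+|\la\dot e_0,\dot e_k\ra|\le c(1+|k|)^{2H-2+\eta}$ and $|\la e_0^\vee,e_k^\vee\ra|\le c(1+|k|)^{-2H+\eta}$. Moreover $\|\mathsf E\|\prec n^{(1/2-H)_+}$ and $\|\mathsf P\|\le c$.
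\item $\sum_k\big(\|\pi_k\mathsf Ey\|^2+\|\pi_k\mathsf Py\|^2\big)\le c|y|^2$.
\item If $I$ is an interval of integers and $\phi_k\in\HH_k$, then $\|\sum_{k\in I}\phi_k\|^2\le c|I|^{(2H-1)_+}\sum_{k\in I}\|\phi_k\|^2$.
\item For $0\le k<n$, $|e_k|_1+|\dot e_k|_1\prec\omega_n$, and $|ge_k|_1\prec n^{-H}$ for every filter $g$.
\end{enumerate}
\end{lemma}

Below, a \emph{weight} is a function $F(\beta,x)$ bounded with all its derivatives. We set $F_k=F(\beta,X_k)$, where $\beta$ is either $\beta_0$ or $\beta_n$. The next bound is a discrete sewing argument in the spirit of \cite{LT}.

\begin{lemma}\label{l:sew}
Let $Z_k\prec1$, $0\le k<n$, be centered variables in a fixed finite sum of chaoses. Suppose that $Z_k$ depends only on the increments of $B^H$ in $[k/n,(k+L')/n]$, with $L'$ at most a power of $\log n$. Let $\bar H=\max(H,1/2)$. For every weight $F$,
\[
\sum_kF_kZ_k\prec n^{1-H}+n^{\bar H}.
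\]
If the $Z_k$ are even functionals of $B^H$, then $\sum_kF_kZ_k\prec n^{\bar H}$.
\end{lemma}

For sequences $\phi,\psi$ in $\HH$ and an $m\times m$ matrix weight $F$, define
\[
J(F;\phi,\psi)=n^{-1/2}\delta\Big(\sum_kF_kW(\phi_k)\psi_k\Big).
\]
For an integer $K$ and $0\le i<K$, let $I_i=\{k:i/K\le k/n<(i+1)/K\}$ and
\[
Q_i(\phi,\psi)=n^{-1/2}\sum_{k\in I_i}\big(W(\psi_k)W(\phi_k)^T-\la\psi_k,\phi_k\ra I_m\big),\qquad Q_i^j=Q_i(\ell^jw,w).
\]
Set $[F]_j=\sum_{i<K}F(\beta_0,X^0_{i/K}):Q_i^j$. We write $Y\approx Y'$ if $\lim_K\limsup_n\|Y-Y'\|_2=0$. When neither side depends on $K$, this means that the difference tends to zero in $L^2$.

\begin{lemma}\label{l:freeze}
Let the filters $g_j$ be computed at $H_0$ or at $H_n$.
\begin{enumerate}
\item $J(F;e,e^\vee)\approx[F]_0$, and $J(F;g_je,g_0e)\approx[F]_j$ for $j=0,1$. If $F$ is symmetric, then $J(F;\dot e,e^\vee)-J(F;e^\vee,e^\perp)\approx[F]_1$.
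\item Fix $K$ and symmetric matrices $F_i^j$. Then $\sum_{i,j}F_i^j:Q_i^j$ is bounded in $L^4$. It converges stably to a centered Gaussian variable, independent of $(X_0,W)$, with variance $\frac2K\sum_i\la\tr[(F_i^0+\ell F_i^1)^2]\ra$.
\end{enumerate}
\end{lemma}

The last lemma links Skorohod integrals to observable sums. The threshold $1/4$ for weighted quadratic variations is familiar from \cite{NNT}.

\begin{lemma}\label{l:quad}
For any filters $g,g'$ and any symmetric weight $C$,
\[
T_n(\vt_n;C,g,g')=J(\sigma^TC\sigma;g'e,ge)+o_{L^2}(1),
\]
with $\sigma=\sigma(\beta_n,\cdot)$. If the filters are fixed, both sides are bounded in $L^2$.
\end{lemma}

\section{Proofs of the main results}\label{s:proofs}

\subsection{Integration by parts for the whole sample}

Lemmas \ref{l:freeze} and \ref{l:quad} give, for every $h$,
\begin{equation}\label{eq:Sapprox}
h\cdot S_n(\vt_n)\approx[\sigma^TC_0^h\sigma]_0+[\sigma^TC_1^h\sigma]_1.
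\end{equation}
Letting $n$ and then $K$ tend to infinity, we obtain
\begin{equation}\label{eq:clt}
S_n(\vt_n)\to\Gamma^{1/2}Z\ \text{ stably},\qquad|S_n(\vt_n)|^2\ \text{ is uniformly integrable}.
\end{equation}
We now show that $S_n$ acts as the score.

Let $h$ range over a bounded set and put $\vt_t=\vt_0+tN^{-1/2}r_nh$ for $t\in[0,1]$. To avoid differentiating a rough path in $H$, we discretize $t$. Let $\nu=n^4$, call the points $j/\nu$ \emph{nodes}, and let $t^-$ be the last node not exceeding $t$. At a node, $\bX^t$ is the observation vector at $\vt_t$. Between nodes, $\bX^t$ is defined by linear interpolation.

\begin{proposition}\label{p:ibp}
There are centered random variables $V_t$ with the following properties.
\begin{enumerate}
\item $\sup_t\|\sqrt NV_t-h\cdot S_n(\vt_{t^-})(\bX^{t^-})\|_2\to0$.
\item Take $N$ independent copies $(\bX^{t,i},V_t^i)$. Let $F$ be smooth, with $F$ and its derivatives of polynomial growth. Let $F_t$ and $\dot F_t$ be the values of $F$ and $\partial_tF$ at $(t,\bX^{t,1},\dots,\bX^{t,N})$. Then, for every $r>0$,
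\[
\Big|\E F_t-\E F_0-\int_0^t\E\Big[\dot F_v+F_v\sum_iV_v^i\Big]dv\Big|\le c_rn^{-r}\sup_v\big(\|F_v\|_2+\|\dot F_v\|_2\big).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Put $s=(Nn)^{-1/2}$ and $\dot\sigma=h_\beta\cdot\partial_\beta\sigma$. We work between two consecutive nodes. Quantities are evaluated at the left node, and a superscript $\sharp$ refers to the right node.

\emph{Step 1: linearization.} Let $\Phi_k(x)$ be the value at time $(k+1)/n$ of the solution started from $x$ at time $k/n$. Put $\ve'=1/(n\ve)$ and $\tilde B_u=n^HB^H_{u/n}$. Then $\Phi_k(x)=x+\ve Y_k$, where $Y_k$ is the value $y_1$ in the system
\[
dy_r=\ve'b\big(\tfrac{k+r}n,\beta,x_r\big)dr+\sigma(\beta,x_r)\,d\tilde B_{k+r},\qquad dx_r=\ve\,dy_r,\qquad(x_0,y_0)=(x,0).
\]
Regard $\ve$ and $\ve'$ as free parameters, so that Proposition \ref{p:rde} applies. At $\ve=\ve'=0$ we have $Y_k=\sigma(\beta,x)W(e_k)$. Hence
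\[
R_k(x):=Y_k-\sigma(\beta,x)W(e_k)=\int_0^1\big[\ve(\partial_\ve Y_k)(r\ve,r\ve')+\ve'(\partial_{\ve'}Y_k)(r\ve,r\ve')\big]dr.
\]
The actual values satisfy $\ve+\ve'\le c\omega_n$. Between nodes, $\log\ve$, $\log\ve'$, $\beta$ and $H$ move by $O(s/\nu)$. By Proposition \ref{p:rde} and \eqref{eq:lip},
\[
R_k=O_\infty(\omega_n),\qquad R_k^\sharp-R_k=O_\infty(\omega_ns/\nu),\qquad X_k^\sharp-X_k=O_\infty(s/\nu).
\]
On vectors with $x_0=0$, define the invertible triangular operator
\[
(\mathsf Ax)_k=\ve^{-1}\big(x_{k+1}-\nabla\Phi_k(X_k)x_k\big),\qquad0\le k<n.
\]
Subtract $X_{k+1}=\Phi_k(X_k)$ from the same identity at the right node, and multiply by $\nu/\ve$. The second-order Taylor terms are $O_\infty(s^2/(\nu\ve))$, so
\begin{equation}\label{eq:At}
(\mathsf A\partial_t\bX^t)_k=s\big[(h_\tau\sigma_k+\dot\sigma_k)W(e_k)+h_H\sigma_kW(\dot e_k)+\varrho_k\big],\qquad\varrho_k=O_\infty(\omega_n).
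\end{equation}
Applying $D$ to $X_{k+1}=\Phi_k(X_k)$ gives, for $u\in\HH^m$,
\begin{equation}\label{eq:AD}
(\mathsf A\la D\bX^t,u\ra)_k=\sigma_k\la e_k,u\ra+(\mathsf Gu)_k,\qquad(\mathsf Gu)_k=\la G_k+G_k',u\ra.
\end{equation}
Here $G_k=(DR_k)(X_k)=O_\infty(\omega_n)$ has entries in $\HH_k$. The term $G_k'$ comes from the interpolation. It is affine in $t$ and is $O_\infty(s/(\nu\ve))$, hence $O_\infty(\omega_n/n)$. Thus $\mathsf A$ removes the derivative of the past, up to the negligible term $G_k'$.

\emph{Step 2: the main direction.} Let $\sigma^+=\sigma^Ta^{-1}$, $\Pi=\sigma^+\sigma$ and
\[
M=h_\tau\Pi+\sigma^+\dot\sigma-(I_m-\Pi)(\sigma^+\dot\sigma)^T.
\]
Since $\sigma\Pi=\sigma$ and $\dot a=\dot\sigma\sigma^T+\sigma\dot\sigma^T$,
\begin{equation}\label{eq:M}
\sigma M=h_\tau\sigma+\dot\sigma,\qquad\tfrac12(M+M^T)=\sigma^TC_0^h\sigma,\qquad h_H\Pi=\sigma^TC_1^h\sigma.
\end{equation}
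Define
\[
u_0=\mathsf E\big(M_kW(e_k)+h_H\Pi_kW(\dot e_k)\big)_k-h_H\mathsf P\big(\Pi_kW(e_k^\vee)\big)_k.
\]
Then $\sigma_k\la e_k,u_0\ra$ is the bracket in \eqref{eq:At} without $\varrho_k$. The last term of $M$ and the term in $\mathsf P$ do not affect this identity. Their role is to cancel the unobservable part of the divergence. Indeed, by Lemma \ref{l:freeze},
\[
n^{-1/2}\delta(u_0)=J(M;e,e^\vee)+h_H\big(J(\Pi;\dot e,e^\vee)-J(\Pi;e^\vee,e^\perp)\big)\approx[M]_0+[h_H\Pi]_1.
\]
The matrices $Q_i^0$ are symmetric. Therefore \eqref{eq:M} and \eqref{eq:Sapprox} yield
\begin{equation}\label{eq:u0}
n^{-1/2}\delta(u_0)=h\cdot S_n(\vt_{t^-})+o_{L^2}(1).
\end{equation}
This holds along any sequence of nodes, and so uniformly in $t$.

\emph{Step 3: the correction.} Both $G_k$ and $DG_k$ act on $u$ only through $\pi_ku$. By Points 1 and 2 of Lemma \ref{l:noise}, for every vector $y$,
\begin{equation}\label{eq:op}
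|\mathsf{GE}y|+|\mathsf{GP}y|+\|(D\mathsf G)\mathsf Ey\|_{HS}+\|(D\mathsf G)\mathsf Py\|_{HS}\le\mathcal M|y|,
\end{equation}
where
\[
\mathcal M=c\max_k\big(\|G_k\|+\|DG_k\|+n\|G_k'\|+n\|DG_k'\|\big)\prec\omega_n.
\]
Let $\sigma^+$ also denote the block diagonal matrix with blocks $\sigma_k^+$, and put $\mathsf K=\mathsf{GE}\sigma^+$. As $\max_k\|D\sigma_k^+\|\prec1$, both $\|\mathsf K\|$ and $\sup_{|y|=1}\|(D\mathsf K)y\|_{HS}$ are $\prec\omega_n$.

Choose an integer $l$ with $n\omega_n^{2l}\le n^{-1}$. Let $\xi$ be the sum of the values of $\tr(\mathsf K^T\mathsf K)^l$ at the two ends of the current interval, so that $\xi\prec n^{-1}$. Set $\chi=1-\varsigma(2\cdot4^l\xi)$. Since $\mathsf K$ is affine in $t$, we have $\|\mathsf K\|\le1/2$ on the whole interval whenever $\xi\le4^{-l}$. By Markov's inequality, $\P(\chi\ne1)$ decays faster than any power of $n$. The same holds for $\|1-\chi\|_{1,p}$, because $D\xi$ is polynomially bounded in every $L^p$.

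On $\{\xi\le4^{-l}\}$, define
\[
y=(I+\mathsf K)^{-1}(\varrho-\mathsf Gu_0),\qquad u=s(u_0+\mathsf E\sigma^+y).
\]
By \eqref{eq:At}, \eqref{eq:AD} and the invertibility of $\mathsf A$, we have the exact identity
\begin{equation}\label{eq:match}
\la D\bX^t,\chi u\ra=\chi\,\partial_t\bX^t.
\end{equation}
The coefficients defining $u_0$ are $O_\infty(1)$. So \eqref{eq:op} bounds $\varrho-\mathsf Gu_0$ and its derivative by $\omega_n\sqrt n$, in the sense of $\prec$. The same bound holds for $\chi y$ and its derivative, since
\[
Dy=(I+\mathsf K)^{-1}\big(D(\varrho-\mathsf Gu_0)-(D\mathsf K)y\big).
\]
By \eqref{eq:mall} and the bound on $\|\mathsf E\|$,
\[
n^{-1/2}\delta(\chi\mathsf E\sigma^+y)\prec n^{(1/2-H)_+}\omega_n.
\]
This tends to zero by \eqref{eq:gain}. Together with \eqref{eq:u0}, it proves Point 1 for $V_t=\delta(\chi u)$.

\emph{Step 4: duality.} Let $\bar\chi=\prod_i\chi^i$, which is constant in $t$ between nodes. By \eqref{eq:match} and the duality between $D$ and $\delta$, applied to each copy,
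\[
\frac d{dt}\E[\bar\chi F_t]=\E[\bar\chi\dot F_t]+\sum_i\E\Big[F_tV_t^i\prod_{j\ne i}\chi^j\Big].
\]
Integrate over the interval and remove the cutoffs by H\"older's inequality. The numbers $N$, $\nu$ and $\|V_t\|_4$ grow at most polynomially, while $\P(\bar\chi\ne1)$ decays faster than any power. Summing over the intervals proves Point 2.
\end{proof}

\subsection{Proof of Theorem \ref{th:lamn}}

We treat at the same time $N\to\infty$ independent copies of \eqref{eq:model}, which will be needed for Theorem \ref{th:ips}. For $N=1$ put $(\bar S_n,\bar\Gamma_n)=(S_n(\vt_0),\Gamma_n(\vt_0))$. For $N\to\infty$ put
\begin{equation}\label{eq:Sbar}
\bar S_n=N^{-1/2}\sum_i\big(S_n(\vt_0)(\bX^i)-\E_{\vt_0}S_n(\vt_0)\big),\qquad\bar\Gamma_n=\E\Gamma.
\end{equation}

\emph{Step 1: recentering.} We claim that, for one path observed under $\vt_n$,
\begin{equation}\label{eq:shift}
S_n(\vt_0)=S_n(\vt_n)+N^{-1/2}\Gamma_n(\vt_0)h_n+o_{L^2}(1).
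\end{equation}
Fix $h$ and compute $C_j^h$ and $g_j$ at $\vt_0$. Let $\ve_0,\ve_n$ be the values of $\ve$ at $\vt_0,\vt_n$. By \eqref{eq:T}, $h\cdot S_n(\vt_0)$ is the sum of $(\ve_n/\ve_0)^2\sum_jT_n(\vt_n;C_j^h,g_0,g_j)$ and
\[
\frac1{\sqrt n}\sum_{k,j}\Big[\frac{\ve_n^2}{\ve_0^2}\tr\big(C_j^ha(\beta_n,\cdot)\big)\la g_0\bar g_jf_{H_n}\ra-\tr\big(C_j^ha(\beta_0,\cdot)\big)\la g_0\bar g_jf_{H_0}\ra\Big](X_k).
\]
The first part has the approximation \eqref{eq:Sapprox}, so it equals $h\cdot S_n(\vt_n)+o_{L^2}(1)$. Expand the second part to first order in $(\log\ve,\beta,H)$. We have $\partial_Hf=2\ell f$, and $\la g_0\bar g_j\ell^if\ra\to\la\ell^{i+j}\ra$ by \eqref{eq:filter} below. Up to a uniform $o(1)$, the result is
\[
\frac2{n\sqrt N}\sum_k\big\la\tr\big[(C_0^h+\ell C_1^h)a(C_0^{h_n}+\ell C_1^{h_n})a\big]\big\ra(X_k)=N^{-1/2}h^T\Gamma_n(\vt_0)h_n.
\]
This proves \eqref{eq:shift}.

\emph{Step 2: the score along the segment.} We claim that, with the statistics evaluated at $(\bX^{t,i})_i$,
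\begin{equation}\label{eq:score}
\sup_t\Big\|\sum_iV_t^i-h\cdot\bar S_n+t\,h^T\bar\Gamma_nh\Big\|_2\to0.
\end{equation}
Replacing $\bX^{t^-}$ by $\bX^t$ changes $S_n$ and $\Gamma_n$ by $\prec\sqrt n\,s/(\nu\ve)$, which is negligible. So for $N=1$ the claim follows from \eqref{eq:shift} and Point 1 of Proposition \ref{p:ibp}.

For $N\to\infty$, let $Y_t=h\cdot S_n(\vt_0)(\bX^t)$. The same two facts give $\sqrt NV_t=Y_t+o_{L^2}(1)$. The copies are independent and $V_t$ is centered, so
\[
\sum_iV_t^i=N^{-1/2}\sum_i(Y_t^i-\E Y_t)+o_{L^2}(1).
\]
Apply Point 2 of Proposition \ref{p:ibp} with $F_t=Y_t^1$, and use \eqref{eq:clt}:
\[
\sqrt N(\E Y_t-\E Y_0)=\int_0^t\E Y_v^2\,dv+o(1)=t\,h^T\E[\Gamma]h+o(1).
\]
This gives \eqref{eq:score}.

\emph{Step 3: the likelihood ratio.} Let $\Lambda_t=t\,h\cdot\bar S_n-\frac{t^2}2h^T\bar\Gamma_nh$, and consider the open set $O_R=\{|\bar S_n|+|\bar\Gamma_n|<R\}$ of the sample space. Take a smooth $\varphi$ with compact support in $O_R$ and $|\varphi|\le1$. The function $F=\varphi e^{-\Lambda_t}$ satisfies
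\[
\partial_tF=-F\,(h\cdot\bar S_n-t\,h^T\bar\Gamma_nh),\qquad|F|+|\partial_tF|\le c_R.
\]
By Proposition \ref{p:ibp} and \eqref{eq:score}, $\E F_1-\E F_0\to0$ uniformly in $\varphi$. Writing $P_0,P_1$ for the laws of the sample at $t=0,1$, this says that
\begin{equation}\label{eq:tv}
\big\|1_{O_R}(e^{-\Lambda_1}P_1-P_0)\big\|_{TV}\to0.
\end{equation}
Since $\bar S_n$ and $\bar\Gamma_n$ are tight under $P_0$, we conclude that
\begin{equation}\label{eq:lan}
\log\frac{dP_1}{dP_0}=h\cdot\bar S_n-\frac12h^T\bar\Gamma_nh+o_\P(1),
\end{equation}
uniformly for bounded $h$. With \eqref{eq:clt}, this proves the theorem in the bounded case.

\emph{Step 4: localization.} Take a smooth $\chi_0:\R^d\to[0,1]$ with compact support in $O$, equal to $1$ near a large compact set. Replace $b$ by $\chi_0b$, and $\sigma$ by the $d\times(m+d)$ matrix $(\chi_0\sigma,(1-\chi_0)I_d)$. Replace $X_0$ by a fixed point when it lies outside the compact set. This is a bounded model.

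The two solutions, and their statistics, agree when the original path stays in $\{\chi_0=1\}$. By Assumption \ref{as:reg} and Point 2 of Proposition \ref{p:rde}, the probability of the opposite event can be made arbitrarily small for large $n$, under both $\vt_0$ and $\vt_n$. Hence \eqref{eq:tv} and the stable convergence pass to the original model. So do \eqref{eq:shift} and the bound of Lemma \ref{l:quad}, as statements in probability. \qed

\subsection{Proof of Theorem \ref{th:est}}

Apply Lemma \ref{l:quad} under $\vt_0$ to the filter $e^{i\lambda}-1$. For smooth symmetric $C$,
\begin{equation}\label{eq:pre}
\frac1{n\ve_0^2}\sum_kU_k^TC(X_k)U_k=\frac{4-4^{H_0}}n\sum_k\tr\big(Ca(\beta_0,\cdot)\big)(X_k)+O_\P(n^{-1/2}).
\end{equation}
The same holds for $U_k'$ with an extra factor $4^{H_0}$. Thus $\tilde H-H_0=O_\P(n^{-1/2})$.

Write $a_\beta=a(\beta,X_t)$. By \eqref{eq:pre} and equicontinuity, the contrast defining $\tilde\beta$, minus its value at $\beta_0$, converges in probability in $C^2(\Theta)$ to
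\[
d\log\Big(\frac1d\int_0^1\tr(a_\beta^{-1}a_{\beta_0})dt\Big)-\int_0^1\log\det(a_\beta^{-1}a_{\beta_0})dt.
\]
By Jensen's inequality and Assumption \ref{as:id}, $\beta_0$ is the unique minimizer. The Hessian there is the quadratic form $h_\beta\mapsto\min_{c\in\R}\int_0^1\tr[(cI_d+a^{-1}\dot a)^2]dt$. It is positive definite because $\Gamma$ is. By \eqref{eq:pre}, the gradient of the contrast at $\beta_0$ is $O_\P(n^{-1/2})$. Hence $\tilde\beta-\beta_0=O_\P(n^{-1/2})$. Using \eqref{eq:pre} again, $\tilde\tau-\tilde H\log n=\log\ve_0+O_\P(n^{-1/2})$. So $\tilde h_n=r_n^{-1}(\tilde\vt_n-\vt_0)$ is tight.

The limiting likelihood ratios in Theorem \ref{th:lamn} are positive with mean one. The laws are therefore mutually contiguous, and \eqref{eq:shift} holds in probability under $\vt_0$. In a bounded set, $\tilde h_n$ takes a bounded number of deterministic values. It follows that
\[
S_n(\tilde\vt_n)=S_n(\vt_0)-\Gamma\tilde h_n+o_\P(1).
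\]
Since $\Gamma_n(\tilde\vt_n)\to\Gamma$, substitution in \eqref{eq:est} gives the expansion of $\hat\vt_n$. By Le Cam's third lemma, the normalized error has the limit $\Gamma^{-1/2}Z$ under $\vt_0+r_nh_n$ for every bounded $(h_n)$. Thus \eqref{eq:minimax} is attained.

Finally, in the variables $(h_\tau+\la\ell\ra h_H,h_\beta,h_H)$, the form \eqref{eq:Gamma} is block diagonal, with last entry $2d(\la\ell^2\ra-\la\ell\ra^2)$. This gives the limit law of $\hat H_n$. \qed

\subsection{Proof of Theorem \ref{th:ips}}

We compare \eqref{eq:ips} with independent particles by a change of measure, as Sznitman \cite{Szn} and Shiga and Tanaka \cite{ShT} did for Markov systems. Write $\alpha\cdot b=\sum_l\alpha_lb_l$. Under the reference measure $Q_\vt$, the $X^i$ are independent solutions of \eqref{eq:model} with the drift $\alpha_0\cdot b(x,\mu_t)$. This drift is $H_0$-H\"older in time by Point 3 of Proposition \ref{p:rde}. So \eqref{eq:lan} holds for the reference model, with $\bar S_n$ as in \eqref{eq:Sbar}. Put $\Sigma^i_t=e^{-\tau}\sigma(\beta,X_t^i)^{-1}$.

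\emph{Step 1: a path determines its noise.} We use trapezoid sums, as is done for rough integrals in \cite{LST}. Work at $\vt_0$ and omit $i$. By Point 3 of Proposition \ref{p:rde} with $l=3$,
\[
\tfrac12(\Sigma_k+\Sigma_{k+1})\Delta X_k-\int_{k/n}^{(k+1)/n}\Sigma_r\,\alpha_0\cdot b(X_r,\mu_r)dr-\Delta B^H_k
\]
is a finite sum of terms $n^{-2H}F_kZ_k$ and $n^{-3H}F_k'Z_k'$, plus a remainder $\prec n^{-4H}+n^{-1-H}$. Here $F,F'$ are weights and the $Z_k'$ are odd. The trapezoid rule cancels the symmetric part of the second iterated integral. So the $Z_k$ are normalized L\'evy areas, which are centered and even. By Lemma \ref{l:sew}, the sum over $k<nt$ is
\[
\prec n^{\bar H-2H}+n^{1-4H}+n^{-H},
\]
and tends to zero. Hence $B^H$ is a measurable function of $X$.

\emph{Step 2: the Girsanov density.} Represent $B^{i,H}$ as the Volterra transform of a Brownian motion $\mathcal W^i$, the same for all $H$, and let $\zeta_i=(X_0^i,\mathcal W^i)$. Shifting $B^{i,H}$ by $\int u\,dt$ corresponds to shifting $\mathcal W^i$ by $\int\mathcal K_Hu\,dt$, where
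\begin{equation}\label{eq:K}
\mathcal K_Hu(t)=c_H't^{1/2-H}u_t+c_H''t^{H-1/2}\int_0^t\frac{(u_t-u_r)r^{1/2-H}}{(t-r)^{H+1/2}}dr.
\end{equation}
This is a multiple of $t^{H-1/2}D_{0+}^{H-1/2}(r^{1/2-H}u)$, see \cite{NO}, and the constants are continuous in $H$. Fix $\gamma\in((H_0-1/2)_+,H_0^2)$. Near $H_0$, the operator $\mathcal K_H:C^\gamma\to L^2[0,1]$ is bounded and continuous in $H$.

The density of \eqref{eq:ips} at $(\alpha,\vt)$ with respect to $Q_\vt$ is
\[
\mathcal L=\exp\sum_i\Big(\int_0^1v^i\cdot d\mathcal W^i-\frac12\int_0^1|v^i|^2dt\Big),\qquad v^i=\mathcal K_H\big[\Sigma^i\big(\alpha\cdot b(X^i,\mu^N)-\alpha_0\cdot b(X^i,\mu)\big)\big].
\]
To check Novikov's condition, take $\gamma'<H_0$ close to $H_0$. The argument of $\mathcal K_H$ is bounded. By interpolation and Point 4 of Proposition \ref{p:rde}, its $C^\gamma$ norm is at most $c(1+\max_j\mathcal R_j)^{\gamma/\gamma'^2}$, and this exponent is less than one.

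Now take $\alpha=\alpha_0+N^{-1/2}h'$ and $\vt=\vt_n=\vt_0+N^{-1/2}r_nh$. Let
\[
G^\vt(\zeta_1,\zeta_2)=\mathcal K_H\big[\Sigma^1\,\alpha_0\cdot\big(b(X^1,X^2)-b(X^1,\mu)\big)\big],\qquad G=G^{\vt_0}.
\]
The mean of $G$ in $\zeta_2$ is zero. By Point 2 of Proposition \ref{p:rde}, the mean of $G^{\vt_n}$ in $\zeta_2$ has norm $O(|\vt_n-\vt_0|)=o(N^{-1/2})$ in $L^2(\Omega\times[0,1])$. By Point 4, $X$ is continuous in $\vt$ in $L^p(\Omega;C^\gamma)$ under the present coupling too, because its Wong--Zakai approximations are continuous in probability. So $G^{\vt_n}\to G$ in $L^2$, and likewise for the processes $A_l$ of \eqref{eq:Psi}. By orthogonality in $j$,
\[
v^i=\frac1N\sum_{j\ne i}G(\zeta_i,\zeta_j)+N^{-1/2}h'\cdot A(\zeta_i)+o(N^{-1/2})\quad\text{in }L^2(\Omega\times[0,1]).
\]

Let $L_0^2$ be the space of centered square integrable functions of $\zeta$. Let $\mathcal T$ be the Hilbert--Schmidt operator on $L_0^2$ with kernel $\int G(\zeta_1,\zeta_2)\cdot d\mathcal W^1$. Let $\mathsf m=\int(h'\cdot A)\cdot d\mathcal W$, so that $\|\mathsf m\|^2=h'^T\Psi h'$. Expanding the squares, the It\^o isometry and Hoeffding's decomposition give
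\begin{equation}\label{eq:U}
\begin{split}
\log\mathcal L={}&\frac1N\sum_{i\ne j}\big(\mathcal T-\tfrac12\mathcal T^*\mathcal T\big)(\zeta_i,\zeta_j)-\tfrac12\|\mathcal T\|_{HS}^2\\
&+\frac1{\sqrt N}\sum_i(\mathsf m-\mathcal T^*\mathsf m)(\zeta_i)-\tfrac12h'^T\Psi h'+o_\P(1).
\end{split}
\end{equation}

\emph{Step 3: contiguity.} Let $\Xi$ be an isonormal process on $L_0^2$, with divergence $\delta_\Xi$. By the limit theorem for degenerate $U$-statistics \cite{DM}, $\mathcal L$ converges in law to
\[
\mathcal L_\infty=\exp\big(\delta_\Xi(\mathcal T\Xi+\mathsf m)-\tfrac12\|\mathcal T\Xi+\mathsf m\|^2\big).
\]
The process $G$ is adapted in both variables. With $\E_t$ denoting conditioning on $\zeta$ up to time $t$, this gives
\[
\|\E_t\mathcal Tg\|^2\le\int_0^t\E|G_r|^2\,\|\E_rg\|^2dr.
\]
Hence $\|\mathcal T^k\|^2\le\|\mathcal T\|_{HS}^{2k}/k!$, and the Carleman determinant of $I-\mathcal T$ equals one. By the formula for affine transformations of Gaussian measures \cite[Section 6.4]{Bog}, $\E\mathcal L_\infty=1$, and $(I-\mathcal T)\Xi-\mathsf m$ is isonormal under the density $\mathcal L_\infty$. In particular $\mathcal L$ is uniformly integrable, and the particle system and the reference system are mutually contiguous.

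\emph{Step 4: passing to the observations.} By Step 1, the centered versions of the functions $\varphi(X^0_{t_1},\dots,X^0_{t_r})$, with $\varphi$ bounded and Lipschitz, are dense in $L^2_0$. Approximate the two kernels in \eqref{eq:U} by finite combinations of such functions and of their tensor products. The resulting errors are small in $L^2$, uniformly in $N$.

In these finite combinations, replace $X^0_t$ by $X_{\lfloor nt\rfloor/n}$, centering under $\vt_n$. This costs $o_\P(1)$, by $L^2$ continuity and independence. Then replace each centering constant by its value under $\vt_0$. By Point 2 of Proposition \ref{p:rde} it changes by $o(N^{-1/2})$, which again costs $o_\P(1)$. All this is uniform for bounded $h$.

A diagonal argument now gives statistics $R_n'$ and $S_n'$, not depending on $(h',h)$, such that $R_n'$ approximates the first line of \eqref{eq:U} and $h'\cdot S_n'$ approximates the sum in the second line. Since $\mathcal L$ is uniformly integrable, under $Q_{\vt_n}$,
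\[
\log\E[\mathcal L\mid\text{observations}]=R_n'+h'\cdot S_n'-\tfrac12h'^T\Psi h'+o_\P(1).
\]
The left side is the log-likelihood ratio of the observed particle system with respect to the observed reference system.

By \eqref{eq:clt}, $S_n(\vt_0)$ is asymptotically uncorrelated with each element of $L^2_0$. So by Lindeberg's theorem, under $Q_{\vt_0}$, $\bar S_n$ converges to $\mathcal N(0,\E\Gamma)$ independently of $\Xi$. With \eqref{eq:lan} and Step 3, all four observation laws involved are mutually contiguous. Add \eqref{eq:lan} to the last display, and subtract the same display at $(h',h)=0$. The term $R_n'$ cancels and the claimed expansion follows.

By Le Cam's third lemma, the limit law of $(S_n',\bar S_n)$ under the particle system is obtained by tilting with $\mathcal L_\infty$ at $h'=0$. This leaves the limit of $\bar S_n$ unchanged and independent. By Step 3, it gives $\Xi(\mathsf m-\mathcal T^*\mathsf m)$ the law $\mathcal N(0,h'^T\Psi h')$.

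Under continuous observation, Step 1 shows that $\mathcal L$ itself is the likelihood. Its logarithm is a quadratic polynomial in $h'$. By \eqref{eq:U}, the maximizer is $\Psi^{-1}S_n'+o_\P(1)$, which proves the last assertion. \qed

\section{Proofs of the auxiliary results}\label{s:aux}

\subsection{Proof of Proposition \ref{p:rde}}

Points 3 and 4 are the Euler, a priori and approximation estimates of \cite[Chapters 10, 12 and 15]{FV}.

Point 1. The main theorem of \cite{Ina} states that $y_t$ has finite Sobolev norms of all orders, for a fixed autonomous equation. Its proof gives the uniform version used here, as follows. Treat $z$ as a constant coordinate of the solution. Every derivative in the initial value and the noise solves a linear equation, whose source is polynomial in derivatives of lower order. Variation of constants bounds it by a polynomial in rough path norms of $y$, of the Jacobian and its inverse, of $B^H$, and of the independent copy of $B^H$ that \cite{Ina} uses for Hilbert--Schmidt norms. The drift contributes only Lebesgue integrals, controlled by its integrable bounds. The moments of the Jacobian and its inverse are bounded in \cite{CLL}. All constants depend on the noise only through the variation of its covariance and the Cameron--Martin embedding, and these are uniform in $H$.

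Point 2. Let $Y=(B^{H'}-B^H)/|H'-H|$. We have $\la\kappa_r^H,\kappa_r^{H'}\ra=c(H,H')r^{H+H'}$ with $c$ smooth. So for $|u|\le2$, the variance $v(r)$ of an increment of length $r\le1$ of a component of $B^H+uY$ satisfies
\[
|v^{(j)}(r)|\le cr^{2H_--j},\qquad j=0,1,2,
\]
for any $H_-\in(1/4,1/2)$ below the range of $H$. Adding a large multiple of an independent $B^{H_-}$ makes this variance concave and increasing. Apply \cite[Theorem 10.9]{FH} to the sum and to the added process, and subtract. The covariance of $B^H+uY$ then has $1/(2H_-)$-variation at most $c|t-s|^{2H_-}$ on $[s,t]^2$.

The lifts of $B^H+uY$ are therefore bounded in every $L^p$, in H\"older norms of order below $H_-$. Each level is a polynomial in $u$ of degree at most three, being a limit of such polynomials. Its coefficients are controlled by its values at $u=-1,0,1,2$, so it is Lipschitz in $u$. Taking $u=|H'-H|$, the inhomogeneous $\gamma$-H\"older distance between the lifts of $B^H$ and $B^{H'}$ is $O(|H'-H|)$ in $L^p$. For $\gamma\ge1/2$ only the first level is needed, and Kolmogorov's criterion gives the same bound.

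By \cite[Theorem 4]{BFRS} and \cite{CLL}, the solution is Lipschitz in the rough path and the coefficients, in supremum norm, with a constant having all moments. To pass to $C^\gamma$, use the local estimate \cite[Theorem 10.26]{FV} on intervals where both rough paths have size at most one, and the supremum bound on longer intervals. \qed

\subsection{Proof of Lemma \ref{l:noise}}

On $[-\pi,\pi]$ we can write
\[
f(\lambda)=4c_H^2\sin^2(\lambda/2)|\lambda|^{-1-2H}\big(1+|\lambda|^{1+2H}r_H(\lambda)\big),
\]
with $r_H$ smooth and positive. Thus $f\asymp|\lambda|^{1-2H}$ and $|\ell|\le c(1+|\log|\lambda||)$. Moreover $e_0^\perp/e_0=\partial_H\log c_H-\log|\lambda|-\ell$ is $O(|\lambda|)$ near $0$. For $|r|\le1$, the derivatives of order $i\le2$ of $f^r\ell^j$ are $O(|\lambda|^{r(1-2H)-i-\eta})$. A dyadic partition of unity and two integrations by parts give
\begin{equation}\label{eq:fourier}
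|\la f^r\ell^je^{ik\lambda}\ra|\le c(1+|k|)^{-1-r(1-2H)+\eta}.
\end{equation}

Point 1. The bounds for $e$ and $e^\vee$ follow from \eqref{eq:fourier}. For $\dot e$, differentiate $\la e_0^H,e_k^{H'}\ra$, which is a smooth multiple of the second difference of $|k|^{H+H'}$. Schur's test gives the bound on $\|\mathsf E\|$. The function $\sum_j|e_0^\perp(\lambda+2\pi j)|^2$ is bounded: near $0$ this follows from the estimate above, and at the other multiples of $2\pi$ the zero of $e_0$ absorbs the logarithm in $\ell$. Hence $\|\mathsf P\|\le c$.

Points 2 and 3. By density, take $\phi_k=c_H|\lambda|^{1/2-H}\hat v_k$, where $v_k$ is a step function supported in $[k,k+1]$ and $\hat v(\lambda)=\int e^{i\lambda r}v(r)dr$. Let
\[
\|v\|_*^2=\int(1+|\lambda|)^{1-2H}|\hat v|^2d\lambda.
\]
Then $\|v_k\|_*\le c\|\phi_k\|$. This is clear for $H\ge1/2$. For $H<1/2$, the bound $|\hat v_k|\le\|v_k\|_{L^2}$ shows that $[-1,1]$ carries at most a fraction $1/\pi$ of $\int|\hat v_k|^2$, which suffices.

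Take a smooth compactly supported $\varphi$ equal to $1$ on $[0,1]$. The map $(v_k)\mapsto\sum_k\varphi(\cdot-k)v_k$ is bounded from $\ell^2$ sequences in the Sobolev space of order $\pm1$ to that space. For order $1$ this is immediate, and for order $-1$ it follows by duality. By interpolation, $v=\sum_kv_k$ satisfies
\begin{equation}\label{eq:loc}
\|v\|_*^2\le c\sum_k\|\phi_k\|^2.
\end{equation}

The estimates on $f$ and $\ell$ give, on all of $\R$,
\[
|\lambda|^{1/2-H}\big(|e_0^\vee|+|e_0^\perp|\big)\le c(1+|\lambda|)^{-2H+\eta}.
\]
Let $\hat y=\sum_ky_ke^{ik\lambda}$, which is periodic. By the Cauchy--Schwarz inequality,
\[
\Big|\Big\la\sum_k\phi_k,\mathsf Ey\Big\ra\Big|^2\le c\|v\|_*^2\int|\hat y|^2(1+|\lambda|)^{-1-2H+2\eta}d\lambda\le c|y|^2\sum_k\|\phi_k\|^2,
\]
and likewise for $\mathsf P$. Taking the supremum over $(\phi_k)$ proves Point 2.

For $H\le1/2$, Point 3 follows from \eqref{eq:loc}. For $H>1/2$, the frequencies $|\lambda|>1/|I|$ contribute at most $c|I|^{2H-1}\|v\|_*^2$. At the other frequencies $|\hat v|^2\le c|I|\sum_k\|v_k\|_*^2$, while $|\lambda|^{1-2H}$ has integral $c|I|^{2H-2}$.

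Point 4. The path associated with $e_k$ is a constant plus $n^{-H}\mathsf r_H(nt-k)$, where $\mathsf r_H(u)=\frac12(|u|^{2H}-|u-1|^{2H})$. For $\dot e_k$, replace $\mathsf r_H$ by $\frac12\partial_H\mathsf r_H$. The derivatives of both functions are locally integrable and $O(|u|^{2H-2+\eta})$ at infinity. This gives the first bound. A filter is divisible by $e^{i\lambda}-1$, and $\mathsf r_H'(u+1)-\mathsf r_H'(u)=O(|u|^{2H-3})$ is integrable. This gives the second. \qed

\subsection{Proof of Lemma \ref{l:sew}}

Split the indices into residue classes modulo $L'$, and apply Point 3 of Lemma \ref{l:noise} on each coarser grid. With the Poincar\'e inequality, this gives
\begin{equation}\label{eq:poinc}
\E\Big|\sum_{k\in I}c_kZ_k\Big|^2\prec|I|^{2\bar H-1}\sum_{k\in I}|c_k|^2
\end{equation}
for deterministic $c_k$, scalar or Hilbert space valued. Hence $Z_I=\sum_{k\in I}Z_k\prec|I|^{\bar H}$.

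Put $Z_k=0$ for $k\ge n$. For a dyadic interval $I$ with first point $k$, let $\mathcal A_I=F_kZ_I$. If $I',I''$ are its halves, then
\[
\mathcal A_{I'}+\mathcal A_{I''}-\mathcal A_I\prec(|I|/n)^H|I|^{\bar H}.
\]
There are $O(n/|I|)$ intervals at each of $O(\log n)$ scales. Summing proves the first bound.

Now let the $Z_k$ be even. Then $Z_I'=\sum_{j\in I}(B^H_{j/n}-B^H_{k/n})Z_j$ is odd, hence centered. Its derivative is
\[
\sum_{j\in I}(B^H_{j/n}-B^H_{k/n})DZ_j+\sum_{j\in I}Z_j(\kappa^H_{j/n}-\kappa^H_{k/n}).
\]
Bound the first sum by Point 3 of Lemma \ref{l:noise}, applied pathwise, and the second by \eqref{eq:poinc}. This gives $Z_I'\prec(|I|/n)^H|I|^{\bar H}$. Let $F'=e^\tau\nabla F\sigma$ and redefine $\mathcal A_I=F_kZ_I+F_k'Z_I'$. If $k'$ is the first point of $I''$, then
\[
\mathcal A_{I'}+\mathcal A_{I''}-\mathcal A_I=\big(F_{k'}-F_k-F_k'(B^H_{k'/n}-B^H_{k/n})\big)Z_{I''}+(F'_{k'}-F_k')Z'_{I''}\prec(|I|/n)^{2H\wedge1}|I|^{\bar H}.
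\]
Since $(2H\wedge1)+\bar H>1$, the largest scale dominates the sum. \qed

\subsection{Proof of Lemma \ref{l:freeze}}

The function whose Fourier sum defines $\mathcal P_j$ has $r$th derivative $O(L^{r+4})$, and its series is cut at order $L^2$. Thus, for every $r$ and uniformly in $\lambda$,
\begin{equation}\label{eq:filter}
e^{-i(L^2+1)\lambda}g_j=\varsigma(L\lambda)\ell^jf^{-1/2}+O(L^{-r}\lambda^2).
\end{equation}
Up to the phase, $g_jf_{H_n}^{1/2}$ therefore converges to $\ell_{H_0}^j$ in $L^2[-\pi,\pi]$, and is uniformly bounded when $j=0$. The phase only shifts the index $k$ by $L^2+1$, which changes a negligible number of terms in each block.

\emph{Step 1: freezing the weight.} Let $\tilde F_k=F_k-F(\beta,X_{i/K})$ for $k\in I_i$. By interpolation, $\|\tilde F_k\|_{1,4}\le cK^{-H/2}$. We claim that, for each pair $(\phi,\psi)$ in the statement,
\begin{equation}\label{eq:small}
\|J(\tilde F;\phi,\psi)\|_2\le cK^{-H/2}+o(1).
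\end{equation}
If $\psi=e^\perp$ or $\psi=g_0e$, then $\|\sum y_k\psi_k\|\le c|y|$ and $\|\phi_k\|\le c$. So \eqref{eq:small} follows from \eqref{eq:mall}.

Let $\psi=e^\vee$ and $\phi\in\{e,\dot e\}$, and argue entry by entry. Put $Y_{kl}=\tilde F_k\tilde F_l+\la D\tilde F_k,D\tilde F_l\ra$. By \eqref{eq:mall},
\[
\|J(\tilde F;\phi,\psi)\|_2^2\le\frac cn\sum_{k,l}\la\psi_k,\psi_l\ra\Big(\E[Y_{kl}W(\phi_k)W(\phi_l)]+\la\phi_k,\phi_l\ra\E[\tilde F_k\tilde F_l]\Big).
\]
Two integrations by parts give
\[
\E[Y_{kl}W(\phi_k)W(\phi_l)]=\la\phi_k,\phi_l\ra\E Y_{kl}+\E[D_{\phi_k}D_{\phi_l}Y_{kl}].
\]
By Lemma \ref{l:noise}, the products $\la\psi_k,\psi_l\ra\la\phi_k,\phi_l\ra$ are absolutely summable in $k-l$. The terms containing them contribute at most $cK^{-H}$. By \eqref{eq:dir} and Point 4 of Lemma \ref{l:noise}, the remaining expectation is $\prec\omega_n^2$. Its contribution is $\prec n^{(1-2H)_+}\omega_n^2$, which vanishes by \eqref{eq:gain}. This proves \eqref{eq:small}.

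\emph{Step 2: taking the weight out of the divergence.} For each pair, the kernel $n^{-1/2}\sum_{I_i}\psi_k\otimes\phi_k$ has bounded Hilbert--Schmidt norm, by the bounds just used. Its operator norm is $\prec n^{|H-1/2|-1/2}$, by Lemma \ref{l:noise} and \eqref{eq:filter}. So $u_n=n^{-1/2}\sum_{I_i}W(\phi_k)\psi_k$ is bounded in $L^4$, and $\la g,u_n\ra\to0$ in $L^4$ for each fixed $g\in\HH$.

The frozen weight $F(\beta,X_{i/K})$ converges to $F(\beta_0,X^0_{i/K})$ in $\|\cdot\|_{1,4}$. Approximating the derivative of the limit by simple random variables gives $\la DF(\beta,X_{i/K}),u_n\ra\to0$ in $L^2$. By \eqref{eq:mall},
\[
J(F;\phi,\psi)\approx\sum_iF(\beta_0,X^0_{i/K}):Q_i(\phi,\psi).
\]
For symmetric $F$ we also have $F:(Q_i(\dot e,e^\vee)-Q_i(e^\vee,e^\perp))=F:Q_i(\ell e,e^\vee)$.

\emph{Step 3: comparing kernels.} For $r\in\{0,1/2\}$ consider
\[
\mathsf t_r=n^{-1/2}\sum_{k\in I_i}f^{-r}w_k\otimes f^r\ell^jw_k.
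\]
These are the kernels of $Q_i^j$ and $Q_i(\ell^je,e^\vee)$. Let $c_1,c_2$ be the Fourier coefficients of $f^{-r-r'}$ and $f^{r+r'}\ell^{2j}$. Then
\[
\la\mathsf t_r,\mathsf t_{r'}\ra=\frac1n\sum_{k,l\in I_i}c_1(k-l)c_2(k-l).
\]
By \eqref{eq:fourier}, $c_1(k)c_2(k)=O(|k|^{-2+\eta})$. Dominated convergence and Parseval's identity give the limit $K^{-1}\la\ell^{2j}\ra$. Parseval's identity applies because, at $H_0$, either both functions are square integrable or one has summable coefficients. The limit does not depend on $r,r'$, so $\mathsf t_0-\mathsf t_{1/2}\to0$.

For periodic functions $v,v'$, we have
\[
\Big\|n^{-1/2}\sum_{k\in I_i}vw_k\otimes v'w_k\Big\|\le c\min\big(\|v\|_\infty\|v'\|_{L^2},\|v\|_{L^2}\|v'\|_\infty\big).
\]
In the kernel of $Q_i(g_je,g_0e)$, first replace the second factor by a bounded truncation of $\ell^j$, and then the first factor by $1$. By \eqref{eq:filter}, this shows that $Q_i(g_je,g_0e)-Q_i^j\to0$ in $L^2$. Point 1 follows.

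\emph{Step 4: the Gaussian limit.} By Wick's formula and Parseval's identity, for symmetric $F,F'$,
\[
\operatorname{Cov}(F:Q_i^j,F':Q_{i'}^{j'})\to\frac2K1_{i=i'}\tr(FF')\la\ell^{j+j'}\ra.
\]
The kernel of $Q^j_i$ has bounded Hilbert--Schmidt norm. Its operator norm tends to zero, as one sees by truncating $\ell$. So its contractions vanish. The Peccati--Tudor theorem \cite[Theorem 6.2.3]{NP}, applied jointly with finitely many variables $W(g)$, proves Point 2. \qed

\subsection{Proof of Lemma \ref{l:quad}}

Expand each $X_{k+j}-X_k$ by Point 3 of Proposition \ref{p:rde} with $l=2$. Since $g(0)=0$ and $b$ is $H_0$-H\"older in time, the filtered drift is $\prec n^{-1-H}$. Thus $\ve^{-1}(g*\Delta X)_k-\sigma_kW(ge_k)$ is a finite sum of terms $\ve F_kZ_k$, plus a remainder $\prec n^{-2H}+n^{-1}$. Here $F$ is a weight and $Z_k$ is a combination of normalized second iterated integrals, so $Z_k$ is even.

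Insert this in \eqref{eq:T}. The remainders and the terms in $\ve^2$ contribute $\prec n^{1/2-2H}+n^{-1/2}$. The terms linear in $\ve$ involve odd, hence centered, variables. By Lemma \ref{l:sew} they contribute $\prec n^{-1/2-H}(n^{1-H}+n^{\bar H})$. Both bounds tend to zero.

It remains to treat the leading term. Let $\phi_k=g'e_k$, $\psi_k=ge_k$, and let $F$ be the $(i,j)$ entry of $\sigma^TC\sigma$. Place $\psi_k$ in coordinate $i$ and $\phi_k$ in coordinate $j$. By \eqref{eq:mall},
\[
F_k\big(W^i(\psi_k)W^j(\phi_k)-1_{i=j}\la\psi_k,\phi_k\ra\big)=\delta\big(F_kW^j(\phi_k)\psi_k\big)+\delta\big(\phi_kD_{\psi_k}F_k\big)+D_{\phi_k}D_{\psi_k}F_k.
\]
Sum over $k$ and divide by $\sqrt n$. The first term gives $J$. We have $\|\sum y_k\phi_k\|^2\le\sup(|g'|^2f)|y|^2\prec|y|^2$. So, by \eqref{eq:dir} and Point 4 of Lemma \ref{l:noise}, the other two terms are $\prec n^{-H}$ and $\prec n^{1/2-2H}$.

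For fixed filters, $|g|^2f$ and $|g'|^2f$ are bounded, and \eqref{eq:mall} shows that $J$ is bounded in $L^2$. \qed

\begin{thebibliography}{99}\small
\bibitem{ABP} P. R. Alonso-Martin, H. Boedihardjo, A. Papavasiliou. Statistical inference for fractional diffusions. arXiv:2604.03722.
\bibitem{ACM} C. Amorino, L. Coutin, N. Marie. Fixed-point estimation of the drift parameter in stochastic differential equations driven by rough multiplicative fractional noise. Preprint, 2025.
\bibitem{ANS} C. Amorino, I. Nourdin, R. Shevchenko. Fractional interacting particle system: drift parameter estimation via Malliavin calculus. arXiv preprint, 2025.
\bibitem{APS} C. Amorino, A. Puel, R. Shevchenko. Parameter estimation for discretely observed rough fractional interacting particle systems. arXiv:2611.24287.
\bibitem{BFRS} C. Bayer, P. Friz, S. Riedel, J. Schoenmakers. From rough path estimates to multilevel Monte Carlo. \emph{SIAM J. Numer. Anal.} 54 (2016). arXiv:1305.5779.
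\bibitem{BL} C. Berzin, J. R. Le\'on. Estimation in models driven by fractional Brownian motion. \emph{Ann. Inst. H. Poincar\'e Probab. Stat.} 44 (2008).
\bibitem{Bog} V. I. Bogachev. \emph{Gaussian Measures}. AMS, 1998.
\bibitem{BF} A. Brouste, M. Fukasawa. Local asymptotic normality property for fractional Gaussian noise under high-frequency observations. \emph{Ann. Statist.} 46 (2018).
\bibitem{CSZ} C. Cai, Y. Shang, C. Zhang. Local asymptotic normality for mixed fractional Ornstein--Uhlenbeck process under high-frequency observation. arXiv:2603.16785.
\bibitem{CLL} T. Cass, C. Litterer, T. Lyons. Integrability and tail estimates for Gaussian rough differential equations. \emph{Ann. Probab.} 41 (2013).
\bibitem{CL} T. Cass, T. Lyons. Evolving communities with individual preferences. \emph{Proc. Lond. Math. Soc.} 110 (2015).
\bibitem{Chi} K. Chiba. LAN property for stochastic differential equations driven by fractional Brownian motion of Hurst parameter $H\in(1/4,1/2)$. arXiv:1804.04108.
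\bibitem{CQ} L. Coutin, Z. Qian. Stochastic analysis, rough path analysis and fractional Brownian motions. \emph{Probab. Theory Related Fields} 122 (2002).
\bibitem{DH} L. Della Maestra, M. Hoffmann. The LAN property for McKean--Vlasov models in a mean-field regime. \emph{Stochastic Process. Appl.} 155 (2023).
\bibitem{Doh} G. Dohnal. On estimating the diffusion coefficient. \emph{J. Appl. Probab.} 24 (1987).
\bibitem{DM} E. B. Dynkin, A. Mandelbaum. Symmetric statistics, Poisson point processes, and multiple Wiener integrals. \emph{Ann. Statist.} 11 (1983).
\bibitem{FH} P. Friz, M. Hairer. \emph{A Course on Rough Paths}. Springer, 2014.
\bibitem{FV} P. Friz, N. Victoir. \emph{Multidimensional Stochastic Processes as Rough Paths}. Cambridge University Press, 2010.
\bibitem{FO} M. Fukasawa, T. Ogihara. Malliavin calculus techniques for local asymptotic mixed normality and their application to degenerate diffusions. arXiv:2005.14599.
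\bibitem{FT} M. Fukasawa, T. Takabatake. Asymptotically efficient estimators for self-similar stationary Gaussian noises under high frequency observations. \emph{Bernoulli} 25 (2019).
\bibitem{GJ} V. Genon-Catalot, J. Jacod. On the estimation of the diffusion coefficient for multi-dimensional diffusion processes. \emph{Ann. Inst. H. Poincar\'e Probab. Stat.} 29 (1993).
\bibitem{Gob} E. Gobet. Local asymptotic mixed normality property for elliptic diffusion: a Malliavin calculus approach. \emph{Bernoulli} 7 (2001).
\bibitem{Ina} Y. Inahama. Malliavin differentiability of solutions of rough differential equations. \emph{J. Funct. Anal.} 267 (2014).
\bibitem{Jeg} P. Jeganathan. Some asymptotic properties of risk functions when the limit of the experiment is mixed normal. \emph{Sankhy\=a A} 45 (1983).
\bibitem{KS} K. Kubilius, V. Skorniakov. On some estimators of the Hurst index of the solution of SDE driven by a fractional Brownian motion. arXiv:1507.07180.
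\bibitem{LY} L. Le Cam, G. L. Yang. \emph{Asymptotics in Statistics}, 2nd ed. Springer, 2000.
\bibitem{LN} J.-M. Leahy, T. Nilssen. Scaled quadratic variation for controlled rough paths and parameter estimation of fractional diffusions. arXiv:2401.09299.
\bibitem{LNT} Y. Liu, E. Nualart, S. Tindel. LAN property for stochastic differential equations with additive fractional noise and continuous time observation. \emph{Stochastic Process. Appl.} 129 (2019).
\bibitem{LST} Y. Liu, Z. Selk, S. Tindel. Convergence of trapezoid rule to rough integrals. \emph{Ann. Inst. H. Poincar\'e Probab. Stat.} 59 (2023).
\bibitem{LT} Y. Liu, S. Tindel. Discrete rough paths and limit theorems. \emph{Ann. Inst. H. Poincar\'e Probab. Stat.} 56 (2020).
\bibitem{NNT} I. Nourdin, D. Nualart, C. A. Tudor. Central and non-central limit theorems for weighted power variations of fractional Brownian motion. \emph{Ann. Inst. H. Poincar\'e Probab. Stat.} 46 (2010).
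\bibitem{NP} I. Nourdin, G. Peccati. \emph{Normal Approximations with Malliavin Calculus}. Cambridge University Press, 2012.
\bibitem{Nua} D. Nualart. \emph{The Malliavin Calculus and Related Topics}, 2nd ed. Springer, 2006.
\bibitem{NO} D. Nualart, Y. Ouknine. Regularization of differential equations by fractional noise. \emph{Stochastic Process. Appl.} 102 (2002).
\bibitem{ShT} T. Shiga, H. Tanaka. Central limit theorem for a system of Markovian particles with mean field interactions. \emph{Z. Wahrsch. Verw. Gebiete} 69 (1985).
\bibitem{Szn} A.-S. Sznitman. Nonlinear reflecting diffusion process, and the propagation of chaos and fluctuations associated. \emph{J. Funct. Anal.} 56 (1984).
\bibitem{ST} G. Szymanski, T. Takabatake. Asymptotic efficiency for fractional Brownian motion with general noise. arXiv:2311.18669.
\end{thebibliography}

\end{document}
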